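# Global well-posedness of planar flows of the hard-sphere gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a gas of hard spheres, kinetic theory gives viscosities and a heat conductivity proportional to $\sqrt\theta$. We prove that the corresponding planar Navier–Stokes–Fourier system has a unique global strong solution for all $H^1$ data with specific volume and temperature bounded away from zero. The solution is bounded uniformly in time and converges to equilibrium. Neither the data nor any parameter is assumed small. The main step bounds the density through the entropy production, using a multiscale two-point version of the momentum equation divided by the viscosity.

## 1. Introduction

In Lagrangian mass coordinates, planar flows of an ideal gas with specific volume $v$, velocity $\mathbf u=(u^1,u^2,u^3)$ and temperature $\theta$ satisfy

$$
v_t=u^1_x,\qquad \mathbf u_t=\boldsymbol\sigma_x,\qquad c_v\theta_t=q_x+\boldsymbol\sigma\cdot\mathbf u_x, \tag{1}
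$$

where

$$
\sigma^i=a_iu^i_x-\delta_{i1}P,\qquad a_i=\frac{\mu_i(\theta)}v,\qquad P=\frac{R\theta}v,\qquad q=\frac{\kappa(\theta)\theta_x}v .
$$

We write $u,\sigma,\mu,a$ for $u^1,\sigma^1,\mu_1,a_1$. The usual one-dimensional system is the case $u^2=u^3=0$.

For the hard-sphere Boltzmann equation, the Chapman–Enskog expansion gives (1) with

$$
\mu_i=\tilde\mu_i\sqrt\theta,\qquad \kappa=\tilde\kappa\sqrt\theta,\qquad R/c_v=2/3. \tag{2}
$$

We settle the question of whether large solutions of (1)–(2) can break down in finite time. They cannot.

### Previous results

For constant coefficients, global large solutions are due to Kazhikhov–Shelukhin [1] and Kazhikhov [2]. Uniform bounds and convergence on the line are due to Jiang [3] and Li–Liang [4]. Jenssen–Karper [5] and Pan–Zhang [6] allowed $\kappa=\theta^\beta$ with constant viscosity. Temperature dependence of the viscosity is singled out in [5] as especially problematic.

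To our knowledge, each earlier global strong-solution result for large data and temperature-dependent viscosity requires a parameter to be small or large in terms of the data.

* Liu–Yang–Zhao–Zou [7] allow general $\mu(\theta),\kappa(\theta)$, but need $R/c_v$ small.
* Wang–Zhao [8] treat $\mu,\kappa\propto h(v)\theta^\alpha$ with $|\alpha|$ small.
* Sun–Zhang–Zhao [9] treat $\mu\propto\theta^\alpha$, $\kappa\propto\theta^\beta$ on an interval with $\alpha$ small. Wang–Zhang [10], improving a result of Dong–Guo, treat $H^1$ data on unbounded domains, again with $\alpha$ small. See Li–Liu [11] for planar magnetohydrodynamics.
* Li–Lu–Shang [12] allow vacuum, for $\alpha>2$, $\beta>2\alpha+4$ and a sufficiently high boundary temperature.

None of these results covers (2) with arbitrary data.

### New results

Assume that $\mu_i,\kappa\in C^2(0,\infty)$ and that, for some $K\ge1$ and $\lambda<2$,

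$$
K^{-1}\sqrt\theta\le\mu\le K(1+\theta)^\lambda,\qquad K^{-1}\mu\le\mu_i,\kappa\le K\mu,\qquad \theta|\mu_i'|+\theta^2|\mu_i''|\le K\mu . \tag{H}
$$

This includes (2). It also includes coefficients proportional to $(1+\theta)^\lambda$ or to $\sqrt\theta+\theta^\lambda$, for $1/2\le\lambda<2$.

Let $\Omega$ be $\mathbb R$ or a circle of any length. A *strong solution* on $[0,T)$ is a solution with the following properties for each $T'<T$:

* $(v-1,\mathbf u,\theta-1)\in C([0,T'];H^1)$;
* $\mathbf u_t,\theta_t,\mathbf u_{xx},\theta_{xx}\in L^2(\Omega\times(0,T'))$;
* $v$ and $\theta$ are bounded away from zero on $\Omega\times[0,T']$.

**Theorem 1.** *Assume (H), and let $R,c_v>0$ be arbitrary. Let $(v_0-1,\mathbf u_0,\theta_0-1)\in H^1(\Omega)$, with $\inf v_0>0$ and $\inf\theta_0>0$. Then (1) has a unique strong solution on $[0,\infty)$ with these data. There is a constant $C$, depending on the solution but not on time, such that*

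$$
C^{-1}\le v,\theta\le C,\qquad \|(v-1,\mathbf u,\theta-1)(t)\|_{H^1}\le C .
$$

*Moreover, $\|(v_x,\mathbf u_x,\theta_x)(t)\|_{L^2}\to0$ as $t\to\infty$. On $\mathbb R$ the solution converges uniformly to $(1,0,1)$. On the circle it converges uniformly to the constant state with the same volume, momentum and energy.*

**Corollary 2.**

*(a) Global existence, uniqueness, the uniform bounds and the decay of derivatives also hold on a bounded interval or a half-line with walls $\mathbf u=0$, $\theta_x=0$, provided $\mathbf u_0$ vanishes at the walls.*

*(b) Let $\mu_i,\kappa\propto\theta^\alpha$ with $1/2<\alpha<2$, which includes Maxwell molecules. If the temperature of the maximal strong solution has a positive infimum, then that solution is global and satisfies the conclusions of Theorem 1.*

Part (b) is conditional. For pure powers with $\alpha>1/2$, we do not exclude cooling to absolute zero.

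### Method

We start from the idea of Wang–Zhang [10] of dividing the momentum equation by the viscosity:

$$
(u/\mu)_t=(\sigma/\mu)_x+u\,(1/\mu)_t-\sigma\,(1/\mu)_x .
$$

In [10], the last two terms are harmless because $\alpha$ is small. We replace $u/\mu$ by a truncated *relative* velocity of two particles divided by their viscosity, and sum over all dyadic scales around a given particle. The errors are then bounded by $\sqrt\theta/\mu$ times the entropy production and a pressure term. For hard spheres, $\sqrt\theta/\mu$ is constant.

This bounds $\ln v$ by a logarithmic potential of the entropy production (§§3–4). Sections 5–6 show that the potential is bounded. Section 7 bounds the temperature through a quantitative Hölder estimate for $\mathbf u$. To get estimates uniform in time we restart from times of small dissipation, as [10] does for the lower bound on $\theta$.

## 2. Preliminaries

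Rescaling $t$ and $\mathbf u$, we take $c_v=1$. Functions on the circle are regarded as periodic functions on $\mathbb R$. We write $\|\cdot\|$ for the norm of $L^2(\Omega)$, and $I$ for an arbitrary unit interval.

**Local existence.** Let $\mathcal X=C([0,\tau];H^1)\cap L^2(0,\tau;H^2)\cap H^1(0,\tau;L^2)$, with $\tau\le1$. For $W=(\mathbf u,\theta-1)\in\mathcal X$ with the given initial value, put $v=v_0+\int_0^tu_x$ and $A=\operatorname{diag}(\mu_i,\kappa)/v$. The system becomes

$$
W_t-A|_{t=0}W_{xx}=(A-A|_{t=0})W_{xx}+\mathcal R .
$$

Here $\mathcal R$ is a sum of terms $W_xW_x$, $v_xW_x$, $W_x$ and $v_x$, with coefficients locally Lipschitz in $(v,\theta)$. The linear problem on the left is solvable in $\mathcal X$ for $L^2$ forcing. Testing with $W_{xx}$ shows that the constant depends only on the upper and lower bounds of $A|_{t=0}$. Also,

$$
\|W-W(0)\|_{L^\infty_{t,x}}+\|W_x\|_{L^2_tL^\infty_x}+\|v-v_0\|_{L^\infty_tH^1_x}\le C\tau^{1/4}\|W\|_{\mathcal X},
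$$

and likewise for differences. The contraction principle gives a unique local solution. Its lifespan is bounded below in terms of the $H^1$ norm of the data, $\inf v_0$ and $\inf\theta_0$.

Fix the maximal strong solution, defined on $[0,T)$ with $T\le\infty$. **Constants $c,C>0$ may depend on this solution, but never on the points, times or scales under consideration.**

**Entropy.** Define

$$
d=\frac\mu v\Big(\frac{|\mathbf u_x|^2}\theta+\frac{\theta_x^2}{\theta^2}\Big),\qquad D(t)=\int_\Omega d\,dx,\qquad r=\sqrt{\theta/\mu},\qquad \varpi=\frac{r^2}v .
$$

Then

$$
(\ln v)_t=\sigma/\mu+R\varpi, \tag{3}
$$

$$
\frac{|\mathbf u_x|}{\sqrt\theta}+\frac{|\theta_x|}\theta\le C\sqrt{\frac{vd}\mu},\qquad
\frac{|\boldsymbol\sigma|}{\sqrt\theta}+\frac{|q|}\theta\le C\sqrt{\frac{\mu(d+\varpi)}v}. \tag{4}
$$

Let $\Psi(y)=y-1-\ln y$. Testing (1) with $R(1-1/v)$, $\mathbf u$ and $1-1/\theta$ gives

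$$
\sup_{t<T}\int_\Omega\big(|\mathbf u|^2+\Psi(v)+\Psi(\theta)\big)dx+\int_0^TD\,dt\le C. \tag{5}
$$

Hence, at every time:

* $c\le\int_Iv\le C$, $\int_I\theta\le C$ and $\int_I\sqrt{vd}\le C\sqrt D$;
* the sets $\{|\mathbf u|>1\}$, $\{\theta<1/2\}$ and $\{\theta>2\}$ in $\Omega$ have bounded measure, and $\int_{\{\theta>2\}}\theta\le C$;
* $|\mathbf u|+|\ln\theta|\le C$ on at least half of each $I$. We call such points *anchors*.

By (4) and (H),

$$
|r_x|+|(\theta^{1/4})_x|\le C\sqrt{vd},\qquad |\mathbf u_x|\le r\sqrt{vd}. \tag{6}
$$

Integrating from an anchor, and using $r^2\le C\sqrt\theta$, we obtain

$$
c-CD\le r^2\le C+CD,\qquad c\le\int_Ir^2\,dx\le C. \tag{7}
$$

**Windows.** Call a time $s$ *good* if $s=0$ or $D(s)\le\varepsilon_0$. If $\varepsilon_0$ is small, (6) gives

$$
c\le\theta\le C,\qquad |\mathbf u|\le C,\qquad D\le C\qquad\text{at good times}. \tag{8}
$$

By (5), there is $T_0\ge1$ such that $[t-T_0,t]$ contains a good time for every $t\in[0,T)$. A *window* is a set $[s,s+2T_0]\cap[0,T)$ with $s$ good. Every subinterval of $[0,T)$ of length at most one lies in a window.

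## 3. The stress along a particle path

Write $g_{s,t}(x)=\int_s^tg(x,\tau)\,d\tau$.

**Proposition 3.** *There is $m\ge1$ with the following property. Put*

$$
\mathcal K(x)=\Big(1+\ln\frac m{|x|}\Big)\mathbf 1_{\{|x|<m\}},\qquad
\mathcal E_{s,t}=1+\mathcal K*d_{s,t}+(\mathcal K^2*\varpi_{s,t})^{1/2}.
$$

*Then, at every point $x_0$ and for all $0\le s\le t<T$,*

$$
-C(t-s)-C\mathcal E_{s,t}\le(\sigma/\mu)_{s,t}\le-c(t-s)+C\mathcal E_{s,t}.
$$

*Proof.* Fix a smooth even function $\phi$ that equals $1$ on $[-1,1]$, vanishes outside $(-2,2)$, is nonincreasing on $[0,\infty)$, and satisfies $\phi'\le-1$ on $[5/4,7/4]$.

**Step 1: a two-point balance law.** Define

$$
\mathcal A(u,\theta;\hat u,\hat\theta)=\frac{2(u-\hat u)}{\mu(\theta)+\mu(\hat\theta)}\;
\phi\bigg(\frac{u-\hat u}{\sqrt{\theta+\hat\theta}}\bigg)\,\phi\Big(\ln\frac\theta{\hat\theta}\Big).
$$

This function is antisymmetric in the two states. On the diagonal, $\mathcal A_u=1/\mu$ and $\mathcal A_\theta=0$. On its support, $\theta$ is comparable to $\hat\theta$, so $\mu(\theta)$ is comparable to $\mu(\hat\theta)$. A derivative of order $i$ in the velocities and order $l$ in the temperatures, with $0\le i+l\le2$, is therefore bounded by

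$$
C\frac{\sqrt\theta}{\mu(\theta)}\,\theta^{-i/2-l}\le C\theta^{-i/2-l}. \tag{9}
$$

Let $\mathcal A(x,y)$ denote its value at the states of the particles $x$ and $y$. Put

$$
J(x,y)=\mathcal A_u\,\sigma(x)+\mathcal A_\theta\,q(x),
$$

$$
N(x,y)=-\sigma(x)\,\partial_x\mathcal A_u-q(x)\,\partial_x\mathcal A_\theta+\mathcal A_\theta\,(\boldsymbol\sigma\cdot\mathbf u_x)(x).
$$

By (1) and antisymmetry,

$$
\partial_t\mathcal A(x,y)=\partial_xJ(x,y)-\partial_yJ(y,x)+N(x,y)-N(y,x). \tag{10}
$$

We have $J(x,x)=(\sigma/\mu)(x)$. By (4) and (9),

$$
|N(x,y)|\le C\sqrt{d(d+\varpi)}\,(x),\qquad
|\partial_yJ(x,y)|\le C\sqrt{\frac{d+\varpi}v}\,(x)\,\sqrt{vd}\,(y). \tag{11}
$$

The second bound uses the comparability of the two viscosities on the support of $\mathcal A$.

**Step 2: weights.** Choose a constant $L$ with $\int_Iv\le L/2$ for all $I$ and all times. For $j\ge0$, set

$$
z(x,t)=\frac1L\int_{x_0}^xv(y,t)\,dy,\qquad \phi_j=\phi(2^jz),\qquad B_j=\{x:|z|<2^{1-j}\}.
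$$

Since $\int_Iv\ge c$, we have $B_0\subset(x_0-m,x_0+m)$ for a fixed $m$. For $g\ge0$, let $I_j(g)=\int_{B_j}\sqrt{vg}\,dx$. Then

$$
\sum_{j\ge0}2^jI_j(g)^2\le C\int_{B_0}g\,dx. \tag{12}
$$

Indeed, $\int_{B_i}v=2^{2-i}L$, so

$$
2^{j/2}I_j(g)\le C\sum_{i\ge j}2^{(j-i)/2}\Big(\int_{B_i\setminus B_{i+1}}g\Big)^{1/2},
$$

and (12) follows from Young's inequality for sequences.

With $\chi=\mathbf 1_{\{x>x_0\}}$ and integrals over $\mathbb R$, define

$$
M_j=\int\phi_j,\quad \nu_j=\frac{\phi_j}{M_j},\quad b_j=\int\chi\nu_j,\quad
\psi_j=(\chi-b_j)\phi_j,\quad \omega_j=\psi_j-\psi_{j+1}.
$$

Then $\int\nu_j=1$ and $\int\omega_j=0$. The jumps of $\psi_j$ and $\psi_{j+1}$ at $x_0$ cancel, so $\omega_j$ is Lipschitz, and

$$
|\partial_x\omega_j|+M_j|\partial_x\nu_j|\le C2^jv\,\mathbf 1_{B_j}. \tag{13}
$$

Let $\epsilon_j=1-M_{j+1}/M_j$. Since $M_j(b_j-b_{j+1})=\int(\phi_j-\phi_{j+1})(\chi-b_{j+1})$, we have $|b_j-b_{j+1}|\le\epsilon_j$. Therefore

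$$
|\omega_j|\le\phi_j-\phi_{j+1}+\epsilon_j\phi_{j+1},\qquad \|\omega_j\|_{L^1}\le2\epsilon_jM_j=2(M_j-M_{j+1}). \tag{14}
$$

If $x\in B_n\setminus B_{n+1}$ with $n\ge1$, then $M_{n-1}\ge|B_n|\ge|x-x_0|$. Since $\epsilon_j\le\min\{1,\ln(M_j/M_{j+1})\}$, it follows that $\sum_{j\le n}\epsilon_j\le2+\ln(2m/|x-x_0|)$. This bound is trivial for $n=0$. Thus

$$
\sum_j\big(|\omega_j(x)|+\|\omega_j\|_{L^1}\nu_j(x)\big)\le C\mathcal K(x-x_0). \tag{15}
$$

Next let $\tau_j=\|\partial_t\phi_j\|_{L^1}$. We have $|\dot M_j|\le\tau_j$ and $M_j|\dot b_j|\le\tau_j$, so

$$
\|\partial_t\psi_j\|_{L^1}+M_j\|\partial_t\nu_j\|_{L^1}\le4\tau_j. \tag{16}
$$

For $x\in B_j$, (6) gives

$$
L|z_t|=|u(x)-u(x_0)|\le\big(r(x)+CI_j(d)\big)I_j(d).
$$

Since $r=\sqrt{v\varpi}$ and $|B_j|\le2m$, we conclude that

$$
\tau_j\le C2^jI_j(d)\,I_j(d+\varpi). \tag{17}
$$

**Step 3: summation over scales.** Define

$$
\mathcal C_j(t)=\iint\omega_j(x)\nu_j(y)\mathcal A(x,y)\,dx\,dy .
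$$

By (9) and (14), $\sum_j|\mathcal C_j|\le CM_0\le C$.

Differentiate $\mathcal C_j$, use (10), and integrate by parts. The flux terms are

$$
-\iint\partial_x\omega_j(x)\,\nu_j(y)J(x,y)+\iint\omega_j(x)\,\partial_y\nu_j(y)\,J(y,x).
$$

Replace $J(x,y)$ by $J(x,x)$, and $J(y,x)$ by $J(y,y)$. By (11), (13) and (14), the error is at most $C2^jI_j(d)I_j(d+\varpi)$. After this replacement the second integral vanishes, because $\int\omega_j=0$. The first equals $S_j-S_{j+1}$, where

$$
S_j=-\int(\chi-b_j)\,\partial_x\phi_j\,\frac\sigma\mu\,dx .
$$

The terms in which $\partial_t$ falls on the weights are at most $C(\tau_j+\tau_{j+1})$, by (9), (14) and (16). The terms containing $N$ are summed using (11) and (15). With (12) and (17), we get, uniformly in $n$,

$$
\Big|\frac d{dt}\sum_{j<n}\mathcal C_j-S_0+S_n\Big|
\le C\int\mathcal K(x-x_0)\sqrt{d(d+\varpi)}\,dx
+C\Big(\int_{B_0}d\Big)^{1/2}\Big(\int_{B_0}(d+\varpi)\Big)^{1/2}.
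$$

The function $-(\chi-b_n)\partial_x\phi_n$ is a probability density concentrating at $x_0$. So $S_n\to(\sigma/\mu)(x_0,t)$ for almost every $t$, with the locally integrable majorant $\|\sigma/\mu\|_{L^\infty}$. Integrate in time and let $n\to\infty$. Using $\sqrt{d(d+\varpi)}\le d+\sqrt{d\varpi}$, Cauchy–Schwarz and (5), we obtain

$$
\Big|(\sigma/\mu)_{s,t}(x_0)-\int_s^tS_0\,d\tau\Big|\le C\mathcal E_{s,t}(x_0).
$$

**Step 4: the largest scale.** We have

$$
S_0=\frac1L\int|\chi-b_0|\,|\phi'(z)|\,(u_x-Rr^2)\,dx .
$$

Each of the two intervals $\{5/4\le\pm z\le7/4\}$ has length at least one. On one of them, $|\chi-b_0|\ge1/2$. By (7), the term containing $r^2$ therefore lies between $-C$ and $-c$. By (6) and (7), $\int_{B_0}|u_x|\le C(\sqrt D+D)$. Hence

$$
-C-CD\le S_0\le-c+CD,
$$

and (5) completes the proof. ∎

## 4. The specific volume in $L^p$

The next lemma uses the representation formula of Kazhikhov–Shelukhin [1], in the time-uniform manner of Jiang [3].

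**Lemma 4.** *Suppose that, at a point $x$ and for some $A\ge1$, we have $\mathcal E_{s,t}(x)\le A+C(t-s)^{3/4}$ whenever $0\le s\le t\le T'<T$. Then $|\ln v(x,t)|\le CA$ for $t\le T'$.*

*Proof.* By (3),

$$
v(x,t)=e^{(\sigma/\mu)_{0,t}}v_0(x)+R\int_0^te^{(\sigma/\mu)_{s,t}}r^2(x,s)\,ds .
$$

Proposition 3 gives $-CA-C(t-s)\le(\sigma/\mu)_{s,t}\le CA-c(t-s)$. The upper bound follows from (5) and (7).

The same two estimates give a constant $T_1$ such that $\int_{t-T_1}^tr^2\,ds\ge1$ whenever $T_1\le t<T$. For the lower bound, keep only the first term if $t\le T_1$, and only the integral over $[t-T_1,t]$ otherwise. ∎

**Lemma 5.** *We have*

$$
\mathcal E_{s,t}\le\mathcal K*d_{s,t}+C(1+t-s)^{1/2}. \tag{18}
$$

*There is a function $V(x)$ with $v+v^{-1}\le V$ for all $t<T$, such that*

$$
\int_SV^p\,dx\le C_p(1+|S|)\qquad\text{for all }1\le p<\infty\text{ and measurable }S\subset\Omega. \tag{19}
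$$

*Proof.* Let $f=\int_0^Td\,dt\in L^1(\Omega)$, and write $[g]=\sup_I\|g\|_{L^2(I)}$. The kernel $\mathcal K$ is compactly supported and lies in $L^4$. So $[\mathcal K*f]\le C$ and $\mathcal K^2*\varpi_{s,t}\le C[\varpi_{s,t}]$.

Fix $T'<T$, and let $\mathcal B=1+\sup_{t\le T'}[\ln v(t)]$, which is finite. For $s\le t\le T'$, (3) and Proposition 3 give

$$
[\varpi_{s,t}]\le C(\mathcal B+t-s)+C[\varpi_{s,t}]^{1/2}.
$$

The left side is finite, so $[\varpi_{s,t}]\le C(\mathcal B+t-s)$. Hence

$$
\mathcal E_{s,t}\le\mathcal K*d_{s,t}+C(\mathcal B+t-s)^{1/2}.
$$

Lemma 4 now gives $|\ln v|\le C(\sqrt{\mathcal B}+\mathcal K*f)$. Thus $\mathcal B\le C\sqrt{\mathcal B}$, so $\mathcal B$ is bounded independently of $T'$. This proves (18), and we may take $V=Ce^{C_*\mathcal K*f}$.

For (19) we use the argument of Brezis–Merle [13]. On the circle, first restrict $f$ to the $m$-neighbourhood of one period, so that $f\in L^1(\mathbb R)$. Split $f=f_1+f_2$ into nonnegative parts, with $f_1$ bounded and $2pC_*\|f_2\|_{L^1}\le1$. Then $\mathcal K*f_1$ is bounded. By Jensen's inequality,

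$$
e^{pC_*\mathcal K*f_2}-1\le(e^{\mathcal K/2}-1)*(2pC_*f_2)\in L^1(\mathbb R).\qquad∎
$$

## 5. First bounds on temperature and velocity

Put $F=P^2/a$. By (H),

$$
F\le C\theta^{3/2}V,\qquad \boldsymbol\sigma\cdot\mathbf u_x\ge c_1a|\mathbf u_x|^2-F. \tag{20}
$$

We use De Giorgi's method in the following form.

**Lemma 6.** *On a window, let $A_k=\{(x,t):w>k\}$. Suppose that $|A_{k_0}|\le C$, that $b>0$ satisfies $\|1/b\|_{L^p(A_{k_0})}\le C_p$ for all $p<\infty$, and that $\|g\|_{L^\varrho(A_{k_0})}\le C$ for some $\varrho>3/2$. If*

$$
\sup_t\int(w-k)_+^2+\iint_{A_k}bw_x^2\le\iint_{A_k}g\qquad\text{for all }k\ge k_0,
$$

*then $w\le k_0+C$.*

*Proof.* Let $h=(w-k)_+$ and $1<p<2$. The Gagliardo–Nirenberg and Hölder inequalities give

$$
\|h\|_{L^{3p}_{t,x}}\le C\big(\|h\|_{L^\infty_tL^2_x}+\|h_x\|_{L^p_{t,x}}\big)\le C|A_k|^{(1-1/\varrho)/2}.
$$

So $|A_{k'}|\le C(k'-k)^{-3p}|A_k|^{3p(1-1/\varrho)/2}$ for $k'>k$. For $p$ close to $2$, the last exponent exceeds one. Iterating along the levels $k_0+M(1-2^{-n})$ gives $|A_{k_0+M}|=0$ for a large constant $M$. ∎

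**Lemma 7.** *We have $\theta\ge c$ and $|\mathbf u|\le C$ on $\Omega\times[0,T)$.*

*Proof.* Work on a window. Choose $k_0\ge2$ larger than the bounds for $\theta^{-1/2}$ and $|\mathbf u|$ in (8). All level sets below have bounded measure at each time, so (19) applies to them.

By (20), the function $w=\theta^{-1/2}$ satisfies $w_t\le(\kappa w_x/v)_x+CV$. Testing with $(w-k_0)_+^{p-1}$ gives $\sup_t\|(w-k_0)_+\|_{L^p}\le C_p$ for every $p\ge2$. Testing with $(w-k)_+$ then gives the hypotheses of Lemma 6 with $b=\kappa/v$ and $g=CVw$, since $1/b\le CVw$. Hence $\theta\ge c$.

Next, (4) gives $|(\theta^{7/10})_x|\le C\theta^{9/20}\sqrt{vd}$, and Hölder's inequality gives $\int_I\theta^{9/10}V\le C$. Integrating from an anchor yields $\|\theta\|_{L^\infty}^{7/5}\le C(1+D)$. Consequently, on the window,

$$
\iint_{\{|\mathbf u|>1\}}\theta^{12/5}\le C .
$$

By (19) and (20), $F$ is bounded in $L^\varrho$ on this set for every $\varrho<8/5$. Test the equation for $\pm u^i$ with $(\pm u^i-k)_+$. Lemma 6 applies with $b=a_i$, $1/b\le CV$, $g=CF$ and $3/2<\varrho<8/5$. ∎

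**Lemma 8.** *There is $\delta>0$ such that, with $X=a(|\mathbf u_x|^2+\theta_x^2)$ and $Y(t)=\int_\Omega e^{\delta\theta}X\,dx$,*

$$
\sup_{t<T}\int_{\{\theta>2\}}e^{\delta\theta}\,dx\le C,\qquad \int_s^tY\,d\tau\le C(1+t-s).
$$

*Proof.* The function $\xi=\theta+|\mathbf u|^2$ satisfies

$$
\xi_t=(q+2\mathbf u\cdot\boldsymbol\sigma)_x-\boldsymbol\sigma\cdot\mathbf u_x .
$$

Since $\mathbf u$ is bounded and the transport coefficients are comparable,

$$
\xi_x(q+2\mathbf u\cdot\boldsymbol\sigma)\ge ca\theta_x^2-C_1(a|\mathbf u_x|^2+F).
$$

Set $\delta=c_1/(2C_1)$. Choose $k_1\ge2+\sup|\mathbf u|^2$ larger than all values of $\xi$ at good times. Define $G$ by $G(0)=0$ and $G'(y)=\vartheta(y-k_1)e^{\delta y}$, where $\vartheta$ is smooth and nondecreasing, zero on $(-\infty,0]$ and one on $[1,\infty)$. Then

$$
\delta G'\le G''\le\delta G'+C\mathbf 1_{[k_1,k_1+1]}.
$$

Test the equation for $\xi$ with $G'(\xi)$ and use (20). Since $e^{\delta\theta}X\le Cd$ on $\{\xi\le k_1+1\}$, we get

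$$
\frac d{dt}\int G(\xi)+cY\le CD+C\int_{\{\theta>2\}}e^{\delta\theta}\theta^{3/2}V. \tag{21}
$$

We have $|(\theta^{1/2}e^{\delta\theta/2})_x|\le C(\theta/a)^{1/2}(e^{\delta\theta}X)^{1/2}$ and $\int_I\theta/a\le C\int_I\theta^{1/2}V\le C$. Integrating from an anchor gives $\|\theta e^{\delta\theta}\|_{L^\infty}\le C(1+Y)$. Also, for $M\ge2$,

$$
\int_{\{\theta>M\}}\theta^{1/2}V\le M^{-1/4}\int_{\{\theta>2\}}\theta^{3/4}V\le CM^{-1/4}.
$$

So the last term of (21) is at most $C_M+CM^{-1/4}(1+Y)$. Take $M$ large and integrate over a window, at whose initial time $G(\xi)=0$. ∎

## 6. Pointwise bounds on the specific volume

**Proposition 9.** *We have $c\le v\le C$ on $\Omega\times[0,T)$.*

*Proof.* By (18) and Lemma 4, it suffices to prove

$$
(\mathcal K*d_{s,t})(x_0)\le C(1+t-s)^{3/4}\qquad\text{for every }x_0. \tag{22}
$$

We sum Caccioppoli inequalities over the scales of §3. For $|x-x_0|<m$, (19) and Cauchy–Schwarz give $c|x-x_0|^2\le|z|\le C|x-x_0|^{1/2}$. Hence

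$$
c\sum_j\phi_j(x)\le\mathcal K(x-x_0)\le C\Big(1+\sum_j\phi_j(x)\Big). \tag{23}
$$

Let $E=\theta+|\mathbf u|^2/2$. Let $(w,Q)$ be one of the pairs $(u^i,\sigma^i)$ or $(E,\,q+\mathbf u\cdot\boldsymbol\sigma)$, so that $w_t=Q_x$. With $\bar w_j=\int\nu_jw$,

$$
\frac12\frac d{dt}\int\phi_j(w-\bar w_j)^2+\int\phi_jw_xQ
=-\int\partial_x\phi_j\,(w-\bar w_j)Q+\frac12\int\partial_t\phi_j\,(w-\bar w_j)^2. \tag{24}
$$

On $B_j$ we have $|w-\bar w_j|\le I_j(w_x^2/v)\le CI_j(X)$. Since $\mathbf u$ is bounded, $|\partial_t\phi_j|\le C2^j$. So the right side of (24) is at most

$$
C2^jI_j(X)\big(I_j(vQ^2)+I_j(X)\big).
$$

From $X\le C\theta^2d$ we get $\int_{B_0}X\le C\sqrt{DY}$. Moreover,

$$
\int_{B_0}vQ^2\le C\int_{B_0}(\mu X+\theta^2V)\le C(1+Y).
$$

By (5), (12) and Lemma 8, the right sides of (24), summed over $j$ and integrated over $[s,t]$, contribute at most $C(1+t-s)^{3/4}$. The terms at time $s$ are bounded by

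$$
\sum_j\int\phi_jw^2\le C\int\mathcal K(x-x_0)w^2\le C .
$$

For a large constant $\Gamma$,

$$
\Gamma\,\mathbf u_x\cdot\boldsymbol\sigma+E_x(q+\mathbf u\cdot\boldsymbol\sigma)
\ge cX-CP(|\mathbf u_x|+|\theta_x|)\ge cd-C\theta^2\sqrt{Vd}.
$$

By (19) and Lemma 8, $\int\mathcal K(x-x_0)\theta^2\sqrt{Vd}\,dx\le C\sqrt D$. Its integral over $[s,t]$ is at most $C(t-s)^{1/2}$.

Take the corresponding linear combination of the identities (24), sum over $j\le n$, integrate in time, and let $n\to\infty$. This gives

$$
\int_s^t\!\!\int\sum_j\phi_j\,d\;dx\,d\tau\le C(1+t-s)^{3/4}.
$$

With (23) and (5), this proves (22). ∎

## 7. The upper bound on the temperature

By (5), Lemma 8 and Proposition 9, we have $\|P-R\|\le C$. By (8), $\|\mathbf u_x\|+\|\theta_x\|\le C$ at good times. Put

$$
P^i=\delta_{i1}(P-R),\qquad \Sigma^i=a_iu^i_x-P^i,
$$

so that $u^i_t=\Sigma^i_x$.

Fix a compact initial part $[s,T']$ of a window, and let

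$$
\Theta=3+\sup_{\Omega\times[s,T']}\theta<\infty .
$$

All constants below are independent of $\Theta$. On $[s,T']$ we have $a_*\le a_i\le a_*\Lambda$, where $a_*>0$ is a constant and $\Lambda=C\Theta^\lambda\ge1$. Write $g_\ell(x)=\ell^{-1}\int_x^{x+\ell}g$. Fix $\ell_0\in(0,1]$, less than half the length of $\Omega$.

**Lemma 10.** *Let $\gamma=1/(12\sqrt\Lambda)$. For $0<\ell\le\ell_0$ and times in $[s,T']$,*

$$
\|\mathbf u-\mathbf u_\ell\|_{L^\infty}\le C\Lambda^{3/4}\ell^\gamma .
$$

*Proof.* We argue by duality. Fix $i$, a time $t_0\in[s,T']$, and a point, which we take to be $x=0$. Put $\tau=\ell^2+a_*(t_0-t)$ and $\tilde a=a_i/a_*\in[1,\Lambda]$. For $s\le t\le t_0$, we have $\ell^2\le\tau\le C$. Solve

$$
h_\tau=\tilde a\,h_{xx},\qquad h|_{\tau=\ell^2}=(1-|x|/\ell)_+ .
$$

The coefficient is bounded and Hölder continuous, and the maximum principle gives $0\le h\le1$.

We construct a barrier. Let $\langle y\rangle=\sqrt{1+y^2}$, $\varepsilon=1/(4\sqrt\Lambda)$, and

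$$
\varphi(y)=\varepsilon\langle y\rangle+\frac{y^2}{16\Lambda},\qquad
\bar h=2\Big(\frac{\ell^2}\tau\Big)^\gamma e^{-\varphi(x/\sqrt\tau)} .
$$

Then

$$
\varphi''=\varepsilon\langle y\rangle^{-3}+\frac1{8\Lambda},\qquad
(\varphi')^2\le\frac1{8\Lambda}+\frac{y^2}{32\Lambda^2}.
$$

Hence, for any value $\tilde a\in[1,\Lambda]$ and with $y=x/\sqrt\tau$,

$$
\frac\tau{\bar h}(\bar h_\tau-\tilde a\bar h_{xx})
=-\gamma+\frac{y\varphi'}2+\tilde a\big(\varphi''-(\varphi')^2\big)
\ge-\gamma+\varepsilon\Big(\langle y\rangle^{-3}+\frac{y^2}{2\langle y\rangle}\Big)\ge0 .
$$

For the last inequality, the bracket is at least $2^{-3/2}>1/3$, and $\gamma=\varepsilon/3$. Initially $\bar h\ge h$, so $h\le\bar h$ throughout. On the circle, use the sum of the periodic translates of $\bar h$. In both cases,

$$
\|h\|^2\le\|h\|_{L^1}\le C\Lambda^{1/2}\ell^{2\gamma}\tau^{1/2-\gamma}. \tag{25}
$$

From $\frac d{d\tau}\|h_x\|^2\le-2\|h_{xx}\|^2$ and $\|h_x\|^2\le\|h\|\|h_{xx}\|$, we get

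$$
\frac d{d\tau}\big(\tau^{3/4}\|h_x\|^2\big)+\tau^{3/4}\|h_{xx}\|^2\le C\tau^{-5/4}\|h\|^2 .
$$

The initial value of $\tau^{3/4}\|h_x\|^2$ is $2\ell^{1/2}$, and $\gamma\le1/12$. So (25) gives $\int\tau^{3/4}\|h_{xx}\|^2d\tau\le C\Lambda^{1/2}\ell^{2\gamma}$. By Cauchy–Schwarz,

$$
\int\|h_{xx}\|\,d\tau\le C\Lambda^{1/4}\ell^\gamma. \tag{26}
$$

The equations for $u^i$ and $h$ give $\frac d{dt}\int u^i_xh=-\int P^ih_{xx}$. At time $t_0$, we have $\int u^i_xh=u^i_\ell(0)-u^i_\ell(-\ell)$. Integrate from the good time $s$, and use (25) and (26). Since the point was arbitrary,

$$
|u^i_{2\ell}(x)-u^i_\ell(x)|=\tfrac12|u^i_\ell(x+\ell)-u^i_\ell(x)|\le C\Lambda^{1/4}\ell^\gamma .
$$

Summing over the scales $2^{-n}\ell$ costs a factor $C/\gamma\le C\sqrt\Lambda$. ∎

**Proposition 11.** *We have $\theta\le C$ and $\|\mathbf u_x\|+\|\theta_x\|\le C$ on $[0,T)$. On each window, $\int(\|\theta_t\|^2+\|\boldsymbol\sigma_x\|^2)\,dt\le C$.*

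*Proof.* The functions $\sqrt v\,q$, $\Sigma^i/\sqrt{a_i}$ and $\sqrt{a_i}\,u^i_x$ lie in $L^2_tH^1_x\cap H^1_tH^{-1}_x$, locally in time. This justifies the energy identities here and in §8.

Using $(vq)_t=(\kappa\theta_t)_x$, we have

$$
\frac12\frac d{dt}\int vq^2=-\int\kappa\theta_tq_x-\frac12\int u_xq^2=\int(uq-\kappa\theta_t)(\theta_t-\boldsymbol\sigma\cdot\mathbf u_x).
$$

Therefore

$$
\frac d{dt}\int vq^2+c\|\theta_t\|^2\le\Theta^C\big(\|\boldsymbol\sigma\cdot\mathbf u_x\|^2+\|q\|^2\big). \tag{27}
$$

Using $\big((\Sigma^i+P^i)/a_i\big)_t=\Sigma^i_{xx}$, we also have

$$
\frac d{dt}\int\frac{(\Sigma^i)^2}{a_i}+2\|\Sigma^i_x\|^2
=-\int\Big(\frac1{a_i}\Big)_t(\Sigma^i)^2-2\int\Big(\frac{P^i}{a_i}\Big)_t\Sigma^i .
$$

The two time derivatives on the right are bounded by $\Theta^C(|\theta_t|+|u_x|)$. Furthermore,

$$
|\mathbf u_x|\le C(|\Sigma|+\Theta),\qquad \|\Sigma\|^2+\|q\|^2+\|\mathbf u_x\|^2\le C(1+Y).
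$$

So $\mathcal H=\int\big(vq^2+\sum_i(\Sigma^i)^2/a_i\big)$ satisfies

$$
\mathcal H'+c\|\theta_t\|^2+2\|\Sigma_x\|^2\le\Theta^C\big(\|\Sigma\|_{L^4}^4+1+Y\big). \tag{28}
$$

To estimate the quartic term, write

$$
\int\frac{(\Sigma^i)^4}{a_i}=-3\int(u^i-u^i_\ell)(\Sigma^i)^2\Sigma^i_x+\int(\Sigma^i)^3\Big(\partial_xu^i_\ell-\frac{P^i}{a_i}\Big).
$$

Since $|\partial_xu^i_\ell|\le C/\ell$, Lemma 10 and Cauchy–Schwarz give

$$
\|\Sigma\|_{L^4}^4\le\Theta^C\big(\ell^{2\gamma}\|\Sigma_x\|^2+\ell^{-2}\|\Sigma\|^2\big).
$$

Choose $\ell=\ell_0\Theta^{-C'/\gamma}$, with $C'$ so large that the term containing $\|\Sigma_x\|^2$ is absorbed in (28). Integrating and using Lemma 8, we get

$$
\sup_{[s,T']}\mathcal H+\int_s^{T'}\big(\|\theta_t\|^2+\|\Sigma_x\|^2\big)dt
\le\Theta^C\ell^{-2}\le\exp\big(C\Theta^{\lambda/2}\ln\Theta\big). \tag{29}
$$

On the other hand, integration from an anchor and Lemma 8 give

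$$
\sup_Ie^{\delta\theta/2}\le C+C\|e^{\delta\theta/2}\|_{L^2(I)}\|\theta_x\|\le C(1+\mathcal H^{1/2}).
$$

Thus $\Theta\le C\Theta^{\lambda/2}\ln\Theta$. Since $\lambda<2$, we conclude that $\Theta\le C$, independently of $T'$ and of the window. The remaining assertions follow from (29). ∎

## 8. Proofs of the main results

*Proof of Theorem 1.* Put

$$
\eta=\|\mathbf u_x\|+\|\theta_x\|,\qquad \zeta=1+\|\theta_t\|+\|\boldsymbol\sigma_x\| .
$$

We know that $c\le v,\theta\le C$, that $\eta\le C$ and $\int_0^T\eta^2\le C$, and that $\int\zeta^2\le C$ on each window. By interpolation, $\|\boldsymbol\sigma\|_{L^\infty}+\|\mathbf u_x\|_{L^\infty}\le C\zeta^{1/2}$.

To estimate $v_x$, we again divide the momentum equation by the viscosity, following [10]. For $\ell\ge1$, let

$$
Z=(\ln v)_x-\frac{u-u_\ell}\mu .
$$

Differentiating (3) in $x$ and using $\sigma_x=u_t$ gives

$$
Z_t+R\varpi Z=\frac{\partial_tu_\ell}\mu-(u-u_\ell)\Big(\Big(\frac1\mu\Big)_t+\frac{R\varpi}\mu\Big)+\sigma\Big(\frac1\mu\Big)_x+\frac{R(r^2)_x}v .
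$$

Here $\varpi\ge c$, $\|\partial_tu_\ell\|\le2\|\Sigma^1\|/\ell\le C/\ell$, and $\|u-u_\ell\|+\|u-u_\ell\|_{L^\infty}\le C\ell\eta$. Therefore

$$
\|Z(t)\|\le e^{-ct}\|Z(0)\|+\frac C\ell+C\ell\int_0^te^{-c(t-s)}\eta\zeta\,ds,\qquad
\|v_x\|\le C\|Z\|+C\ell\eta. \tag{30}
$$

Taking $\ell=1$ gives $\|v_x\|\le C$. Together with (5), this proves all the stated bounds on $[0,T)$. Local existence then forces $T=\infty$.

As $t\to\infty$, we have $\int_t^{t+1}\eta\zeta\to0$. So (30) gives $\limsup_{t\to\infty}\int_t^{t+1}\|v_x\|^2\le C/\ell^2$ for every $\ell\ge1$. Hence $\int_t^{t+1}\|v_x\|^2\to0$.

Next,

$$
\frac d{dt}\int a_i(u^i_x)^2=\int(a_i)_t(u^i_x)^2-2\int(u^i_t+P^i_x)u^i_t\le C\big(\zeta^{3/2}\eta+\|v_x\|^2\big).
$$

The quantity $\mathcal N=\int\big(vq^2+\sum_ia_i(u^i_x)^2\big)$ is comparable to $\eta^2$. By the last display and (27),

$$
\mathcal N'\le C\big(\zeta^{3/2}\eta+\|v_x\|^2\big).
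$$

The integral of the right side over $[t,t+1]$ tends to zero, by Hölder's inequality and $\int_t^{t+1}\eta^4\to0$. Since $\int_t^{t+1}\mathcal N\to0$ as well, we get $\mathcal N(t)\to0$. Thus $\eta\to0$. Now (30), with $\ell$ arbitrary, gives $\|v_x\|\to0$.

On $\mathbb R$, uniform convergence follows from $\|g\|_{L^\infty}^2\le2\|g\|\|g_x\|$. On the circle, it follows from Poincaré's inequality and the conservation of $\int v$, $\int\mathbf u$ and $\int E$. ∎

*Proof of Corollary 2.* (a) Reflect across the walls, with $v,\theta$ even and $\mathbf u$ odd. This gives $H^1$ data on a circle or on $\mathbb R$. By uniqueness, the solution from Theorem 1 keeps the symmetry, so it satisfies the wall conditions. Conversely, every strong solution with walls reflects to a strong solution, which gives uniqueness.

(b) Suppose $\theta\ge\theta_*>0$ on the maximal interval. Replace $\theta^\alpha$ by a smooth positive function that equals $\theta^\alpha$ for $\theta\ge\theta_*$ and $\sqrt\theta$ for $\theta\le\theta_*/2$. The modified coefficients satisfy (H), and the solution also solves the modified system. It therefore obeys the bounds of Theorem 1. By local existence it is global, and the remaining conclusions follow. ∎

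## References

1. A. V. Kazhikhov, V. V. Shelukhin, *J. Appl. Math. Mech.* 41 (1977).
2. A. V. Kazhikhov, *Siberian Math. J.* 23 (1982).
3. S. Jiang, *Comm. Math. Phys.* 200 (1999).
4. J. Li, Z. Liang, *Arch. Ration. Mech. Anal.* 220 (2016).
5. H. K. Jenssen, T. K. Karper, *SIAM J. Math. Anal.* 42 (2010); arXiv:0906.4737.
6. R. Pan, W. Zhang, *Commun. Math. Sci.* 13 (2015).
7. H. Liu, T. Yang, H. Zhao, Q. Zou, *SIAM J. Math. Anal.* 46 (2014); arXiv:1305.5755.
8. T. Wang, H. Zhao, *Math. Models Methods Appl. Sci.* 26 (2016); arXiv:1505.05252.
9. Y. Sun, J. Zhang, X. Zhao, *J. Differential Equations* 286 (2021).
10. H. Wang, R. Zhang, *Initial and initial boundary value problems for the Navier–Stokes equations with temperature-dependent transport coefficients and large data*, arXiv:2609.24435.
11. J. Li, Z. Liu, *Large-time behavior for one-dimensional planar compressible magnetohydrodynamic equations on unbounded domains*, arXiv:2609.20126.
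12. Y. Li, P. Lu, Z. Shang, *Global strong solutions to the 1D full compressible Navier–Stokes equations with temperature-dependent coefficients and vacuum*, arXiv:2610.04894.
13. H. Brezis, F. Merle, *Comm. Partial Differential Equations* 16 (1991).
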